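\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Condensation of fermion pairs in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove off-diagonal long-range order for a three-dimensional continuum Fermi gas whose attraction is mediated by a molecular channel. If the range of the attraction is large but fixed, the pairs condense in the thermodynamic limit, from zero temperature up to any given temperature below the BCS critical temperature. The order parameter is given by the BCS gap equation, up to an error which vanishes as the range grows.
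\end{abstract}

\maketitle

\section{Introduction}

Following Lieb and Seiringer \cite{LS}, Bose-Einstein condensation has been derived from the many-body Hamiltonian in a growing range of scaling limits, see for instance \cite{BBCS,F,J}. Hainzl's short grand-canonical proof \cite{H} shows what such arguments rest on. The error terms are absorbed by the gap of the kinetic energy, and this gap closes in the thermodynamic limit. For bosons the obstacle was overcome only recently. In \cite{OA1,OA2} condensation of dilute hard spheres is deduced from the positivity of the path integral and an average over random routes.

For fermions the question is whether Cooper pairs \cite{BCS} condense, that is, whether the two-particle density matrix has an eigenvalue of the order of the particle number \cite{Y}. The mathematical theory of pairing has mostly concerned the BCS functional \cite{HHSS,FHSS,HS}, or Hamiltonians with interactions of infinite range \cite{Bo,BP}. Limits of Kac type \cite{LP,BPR} identify the pressure and the local correlations as the range tends to infinity, but they do not give long-range order at any finite range. Such order has been obtained by reflection positivity for special lattice models \cite{Ko}. We know of no proof for a continuum Fermi gas with an interaction of finite range.

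In this paper we give such a proof for the two-channel, or boson-fermion, model. This model was proposed for superconductors in \cite{RR,FL} and is the standard description of a Fermi gas near a Feshbach resonance \cite{HKCW,GR}. We also show that the gap equation gives the value of the long-range order parameter, with the thermodynamic limit taken first. The attraction may be arbitrarily weak. The price is that its range has to be large, although it stays fixed as the volume grows.

We consider spin-$\frac12$ fermions and spinless bosons (the molecules) on the torus $\Lambda=\R^3/L\Z^3$ of volume $V=L^3$. Let $\chi\in C_c^\infty(\R^3)$ be real and even with $\|\chi\|_2=1$, and set
$$
\chi_x=\chi(\cdot-x),\qquad P(x)=c_\downarrow(\chi_x)c_\uparrow(\chi_x),\qquad P(f)=\int_\Lambda f(x)P(x)\,dx .
$$
Thus $P(x)$ annihilates a pair at $x$, and $\|P(x)\|\le1$. With $b(x)$ the bosonic field, the grand-canonical Hamiltonian is
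\begin{equation}\label{Ham}
H_\mu=H_F+H_B-g\int_\Lambda\big(b^\dagger(x)P(x)+P^\dagger(x)b(x)\big)\,dx,
\end{equation}
where
$$
H_F=\sum_{\sigma=\uparrow,\downarrow}d\Gamma_\sigma(-\nabla^2-\mu),\qquad H_B=\nu\,d\Gamma(1-\ell^2\nabla^2),\qquad g=\sqrt{U\nu}.
$$
Here $\nu>0$ is the energy of a molecule at rest, measured from $2\mu$. The last term of \eqref{Ham} is infinitesimally form bounded by the boson number $\N_B$. The Hamiltonian is translation invariant and conserves the charge $\N_F+2\N_B$. The exchange of molecules produces an attraction between the fermions of strength $U$, range $\ell$ and retardation $1/\nu$.

We write $Z$, $Z_F$, $Z_B$ for the partition functions of $H_\mu$, $H_F$, $H_B$ at inverse temperature $\beta=1/T$, and $\langle\cdot\rangle$ for the Gibbs state of $H_\mu$. No symmetry breaking field is added.

\section{Main results}

Let $\epsilon(k)=k^2-\mu$ and $\hat\chi(k)=\int\chi(x)e^{-ik\cdot x}dx$, and put $E(k)=(\epsilon(k)^2+\Delta^2\hat\chi(k)^4)^{1/2}$. BCS theory predicts that the interaction raises the pressure by
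$$
\Phi(U)=\max_{\Delta\ge0}\Big(p(\Delta)-\frac{\Delta^2}{U}\Big),\qquad
p(\Delta)=\frac2\beta\int\ln\frac{\cosh(\beta E(k)/2)}{\cosh(\beta\epsilon(k)/2)}\,\frac{dk}{(2\pi)^3}.
$$
We have $0\le p(\Delta)\le\Delta$, and $p$ is strictly concave in $\Delta^2$. So the maximizer $\Delta_*\le U$ is unique. It is the positive solution of the gap equation
\begin{equation}\label{gap}
\frac1U=\int\hat\chi(k)^4\,\frac{\tanh(\beta E(k)/2)}{2E(k)}\,\frac{dk}{(2\pi)^3}
\end{equation}
if there is one, and zero otherwise. It is nondecreasing in $\beta$, and $T_c$ denotes the temperature below which it is positive. If $\mu>0$ and $\hat\chi$ does not vanish identically on the Fermi sphere, then $T_c>0$ for every $U>0$. The BCS order parameter is
$$
m=\Delta_*/U\le1 .
$$
By uniqueness of the maximizer, $\Phi$ and $m$ are continuous in $(\beta,U)\in(0,\infty]\times(0,\infty)$, and
\begin{equation}\label{der}
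\Phi'(U)=m^2 .
\end{equation}

From now on $\chi$, $\mu\in\R$, $U>0$ and $\beta_0>0$ are fixed, and constants may depend on them. We say that a statement holds \emph{for large $\ell$} if there is an $\ell_0$ such that it holds whenever
\begin{equation}\label{range}
\ell\ge\ell_0,\qquad 0<\nu\le\ell^2,\qquad L\ge L_0(\ell,\nu),\qquad \beta_0\le\beta<\infty .
\end{equation}
The thresholds may depend on error parameters chosen beforehand. In particular, $\ell_0$ does not depend on $L$.

The first theorem is of Lebowitz-Penrose type \cite{LP}. We need it, in a spatially inhomogeneous form, as an input for the second one.

\begin{theorem}\label{pressure}
Let $\delta>0$. For large $\ell$,
$$
\Big|\frac1{\beta V}\ln\frac{Z}{Z_FZ_B}-\Phi(U)\Big|\le\delta .
$$
\end{theorem}

Our main result concerns the operator which annihilates a pair of total momentum zero,
$$
P_0=\int_\Lambda P(x)\,dx=\sum_k\hat\chi(k)^2c_{-k\downarrow}c_{k\uparrow}.
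$$

\begin{theorem}\label{main}
Let $\delta>0$. For large $\ell$,
$$
\Big|\frac{\langle P_0^\dagger P_0\rangle}{V^2}-\frac{\Delta_*^2}{U^2}\Big|\le\delta .
$$
\end{theorem}

\begin{corollary}\label{cor}
Let $0<T_1<T_c$. There is a $c>0$ such that, for large $\ell$ and all $0<T\le T_1$, the two-particle density matrix of the fermions has an eigenvalue larger than $c\langle\N_F\rangle$. The molecules condense as well. With $b_0=V^{-1/2}\int b(x)\,dx$,
\begin{equation}\label{mol}
\frac{\langle b_0^\dagger b_0\rangle}{V}=\frac U\nu\,\frac{\langle P_0^\dagger P_0\rangle}{V^2}+O_{\ell,\nu}(V^{-1}).
\end{equation}
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $\beta_0=1/T_1$ and $\delta=m(T_1)^2/2$. The pair wave function in $P_0$ has squared norm $\sum_k\hat\chi(k)^4\le CV$, so there is an eigenvalue of order $V$. On the other hand $\langle\N_F\rangle\le CV$. This bound and \eqref{mol} are part of Lemma \ref{time} below.
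\end{proof}

\begin{remark}
The range \eqref{range} contains two different physical situations. For $\nu\ell^2=1/2$ a molecule has twice the mass of a fermion, and $g=\sqrt{U/2}/\ell$ is small. This is a narrow resonance, with a dense molecular condensate below $T_c$. For $\nu=\ell^2$ the molecules are only virtual, since their density is $O(\ell^{-2})$ by Lemma \ref{time}. The system is then a Fermi gas with a slightly retarded attraction, and the condensation comes from the Cooper instability of the Fermi sea.
\end{remark}

\begin{remark}
Since $L_0$ does not depend on $\beta$, the results also hold for the zero temperature limit of the Gibbs state in each box. Above $T_c$ we prove that the order parameter is small, not that it vanishes. The proof uses both the range and the retardation of the attraction. It does not cover instantaneous interactions, such as that of the Hubbard model.
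\end{remark}

Section \ref{strategy} sets up the expansion on which everything is based and states three lemmas. Section \ref{condensation} deduces the lower bound of Theorem \ref{main} from them. The lemmas are proved in the last three sections.

\section{Strategy and main steps of the proofs}\label{strategy}

We integrate out the molecules. What remains is a sum over \emph{links}, each joining the point where a molecule is emitted to the point where it is absorbed. The fermions contribute a nonlocal weight, about which we know very little. However, this weight is nonnegative, and it depends only on the endpoints, not on how they are linked. The pair correlation function is the same sum with two unlinked points. We produce two such points, far apart, by cutting one link and reconnecting others along a random path. The fermionic weight does not change under this operation.

The positivity is an instance of Lieb's spin-reflection positivity \cite{L} and is familiar from diagrammatic Monte Carlo methods \cite{BPST}. Averaging over paths with few intersections goes back to \cite{BPP,HM}, and it was used to prove long-range order in \cite{AMMSS,GS}. We learned from \cite{OA1,OA2} to combine it with detours around bad cells, and to control these cells jointly by trace inequalities.

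\subsection{The link expansion}
Points of $\Lambda\times\R/\beta\Z$ are denoted by $X=(x,t)$ and $Y$. The symbol $\T$ means that operators are inserted into the imaginary time evolution at their times. All inserted operators are even in the fermions, so there are no signs.

We use H\"older's inequality in the following form. If $H(t)$ is piecewise constant, not necessarily self-adjoint, and $\|O_i\|\le1$, then
\begin{equation}\label{holder}
\Big|\Tr\T\Big[e^{-\int_0^\beta H(t)dt}\prod_iO_i(t_i)\Big]\Big|\le\exp\Big(\frac1\beta\int_0^\beta\ln\Tr e^{-\beta\operatorname{Re}H(t)}\,dt\Big).
\end{equation}
This follows from the Schatten norm bound $\|e^{-sH}\|_{\beta/s}\le\|e^{-s\operatorname{Re}H}\|_{\beta/s}$, a consequence of Trotter's formula. In our applications $\operatorname{Im}H$ is either bounded, or $H$ conserves the charge and $\operatorname{Im}H$ is bounded in each charge sector.

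For $\mathbf X=(X_1,\dots,X_n)$ and $\mathbf Y=(Y_1,\dots,Y_n)$ let
$$
w(\mathbf X,\mathbf Y)=Z_F^{-1}\Tr\T\Big[e^{-\beta H_F}\prod_{i=1}^nP(X_i)P^\dagger(Y_i)\Big].
$$
This function is symmetric in $\mathbf X$ and in $\mathbf Y$ separately, and
\begin{equation}\label{pos}
0\le w\le1 .
\end{equation}
The upper bound is \eqref{holder}. For the lower bound, write the fermionic Fock space as a tensor product, with $c_\uparrow=c\otimes1$ and $c_\downarrow=(-1)^{\N}\otimes c$. Conjugation by $(-1)^{\N(\N-1)/2}\otimes1$ turns $P(x)$ into $c(\chi_x)\otimes c(\chi_x)$. It leaves $e^{-tH_F}$, which is also a tensor square, unchanged. All these operators are real, so $Z_Fw$ is the square of a real trace.

Let $D(X,Y)$ be $g^2$ times the thermal propagator of the free molecules from $X$ to $Y$. It is the periodization, in the difference $Y-X=(x,t)$, of
\begin{equation}\label{D}
U\nu\ell^{-3}\,d(x/\ell,\nu t),\qquad d(x,u)=\1_{u>0}\,e^{-u}(4\pi u)^{-3/2}e^{-x^2/4u}.
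\end{equation}
Hence $D\ge0$ and $\int D\,dX=\int D\,dY=U$. The spatial integral of $D$ is $U\pi(t)$, where
$$
\pi(t)=\frac{\nu e^{-\nu t}}{1-e^{-\nu\beta}},\qquad 0<t<\beta,
$$
is a probability density with mean at most $1/\nu$. For any kernel $D'\ge0$ put
$$
\Xi(D')=\sum_{n\ge0}\frac1{n!}\int w(\mathbf X,\mathbf Y)\prod_{i=1}^nD'(X_i,Y_i)\,d\mathbf X\,d\mathbf Y .
$$
Duhamel's expansion in $g$ and Wick's rule for the bosons give
\begin{equation}\label{links}
Z=Z_FZ_B\,\Xi(D),\qquad 1\le\Xi(D)\le e^{U\beta V}.
\end{equation}
Indeed, both sides of the identity are entire in $g$ and have the same Taylor coefficients. In the same way, multiplying the term $b^\dagger P$ in \eqref{Ham} by a function $f(X)$ multiplies $D(X,Y)$ by $f(X)$. Inserted operators $P$ and $P^\dagger$ appear as additional arguments of $w$.

By \eqref{pos}, the terms of $\Xi(D)$ define a probability measure $\PP$ on finite sets of links $(X_i,Y_i)$. For bounded $\phi\ge0$,
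$$
\E\prod_i\phi(X_i,Y_i)=\frac{\Xi(\phi D)}{\Xi(D)}.
$$
The pair correlation function $G(X,Y)=\langle\T P(X)P^\dagger(Y)\rangle$ is given by the series for $\Xi(D)$ with the additional arguments $X,Y$ in $w$, divided by $\Xi(D)$. The links have intensity $DG$. By \eqref{pos} and \eqref{holder} we have $0\le G\le1$.

The next lemma lets us pass between equal and unequal times. Set
$$
\C(t)=Z^{-1}\Tr\big[e^{-(\beta-t)H_\mu}P_0^\dagger e^{-tH_\mu}P_0\big],\qquad \C(0)=\langle P_0^\dagger P_0\rangle .
$$

\begin{lemma}\label{time}
Let $\rho_B^0$ be the density of the ideal Bose gas with Hamiltonian $H_B$. Then $\langle\N_F\rangle\le CV$ and $\langle\N_B\rangle\le(\rho_B^0+U/\nu)V$. Moreover, \eqref{mol} holds and
\begin{equation}\label{Ct}
|\C(t)-\C(0)|\le C_{\ell,\nu}Vt,\qquad 0\le t\le\beta .
\end{equation}
\end{lemma}

\begin{proof}
Regard $Z$ as a function of $\mu$ at fixed $\nu$ and $g$. By convexity and \eqref{links},
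$$
\beta\langle\N_F\rangle\le\ln Z(\mu+1)-\ln Z(\mu)\le\ln Z_F(\mu+1)+U\beta V\le C\beta V .
$$
By Wick's rule, $\langle b^\dagger(x)b(y)\rangle$ equals its value in the ideal gas plus
\begin{equation}\label{bb}
g^{-2}\iint D(X,(y,0))\,G(X,Y)\,D((x,0),Y)\,dX\,dY .
\end{equation}
This is at most $U^2/g^2=U/\nu$, which bounds $\langle\N_B\rangle$.

The function $\C$ is convex, and
$$
|\C(\beta)-\C(0)|\le\|[P_0,P_0^\dagger]\|\le CV,\qquad \C'(\beta)-\C'(0)=\big\langle[P_0^\dagger,[H_\mu,P_0]]\big\rangle .
$$
The contribution of $H_F$ to the double commutator has norm at most $C\sum_k|\epsilon(k)|\hat\chi(k)^4\le CV$. The double commutators with $P(x)$ and $P^\dagger(x)$ are sums of boundedly many products of two bounded fermionic fields. So the last term of \eqref{Ham} contributes at most $Cg\int\langle b^\dagger(x)b(x)\rangle^{1/2}dx\le C_{\ell,\nu}V$. It follows that $|\C'|\le C_{\ell,\nu}V$, which is \eqref{Ct}.

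Finally, the average of \eqref{bb} over $x$ and $y$ is
$$
\frac U{\nu V^2}\iint\pi(t)\pi(s)\,\C\big((t+s)\bmod\beta\big)\,dt\,ds .
$$
Together with \eqref{Ct} this gives \eqref{mol}.
\end{proof}

\subsection{The pressure and the upper bound}
Let $M\ge4$ be an integer, to be chosen later. Pick $r\in[M\ell,2M\ell]$ such that $L/2r$ is an integer, and put
$$
\tau=\beta/\lceil\nu\beta\rceil .
$$
If $\nu\beta\ge1$ then $\frac12\le\nu\tau\le1$, and otherwise $\tau=\beta$. By \eqref{range} we have $\tau\ell^3\ge c\ell$, so $\tau\ell^3$ is large. A \emph{cell} is the product of a cube of the grid $\frac r2\Z^3$ and an interval of the grid $\frac\tau M\Z$.

\begin{lemma}\label{mf}
Fix $M$ and $\eta>0$. For large $\ell$ the following holds.

{\rm(a)} $\ln\Xi(D)\ge\beta V(\Phi(U)-\eta)$.

{\rm(b)} Let $D'=\lambda D-D_1$, where $1\le\lambda\le2$ and $D_1$ is constant on products of two cells, with $0\le D_1\le D/2$. Put $U_1(X)=\int D'(X,Y)\,dY$ and $U_2(Y)=\int D'(X,Y)\,dX$. Then
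$$
\ln\Xi(D')\le\int\Phi\Big(\frac{U_1(X)+U_2(X)}2\Big)\,dX+\eta\beta V .
$$
\end{lemma}

Theorem \ref{pressure} is the case $D'=D$. The lemma also gives the upper bound in Theorem \ref{main}. Let $n$ be the number of links, so that $\E n=\iint DG$. At each time difference, the spatial Fourier coefficients of $D$ and of $G$ are nonnegative. Keeping only momentum zero and using \eqref{Ct}, we get
$$
\E n\ge\frac{U\beta}V\int_0^\beta\pi(t)\C(t)\,dt\ge U\beta V\Big(\frac{\C(0)}{V^2}-\frac{C_{\ell,\nu}}V\Big).
$$
By Jensen's inequality and Lemma \ref{mf}, for $0<\eps\le1$,
$$
\ln(1+\eps)\,\E n\le\ln\frac{\Xi((1+\eps)D)}{\Xi(D)}\le\beta V\big(\Phi((1+\eps)U)-\Phi(U)+2\eta\big).
$$
Now use \eqref{der}, choosing first $\eps$ and then $\eta$ small. This yields $\C(0)/V^2\le m^2+\delta$ for large $\ell$.

\subsection{Labels and coins}
Let $\LL=2r\Z^3/L\Z^3$, with its nearest-neighbor edges. For an edge $e$, let $Q_e$ be the cube of side $r$ centered at the midpoint of $e$. These cubes are disjoint. For $z\in\LL$ put
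$$
\hat Q_z=z+[-3r,3r)^3,\qquad I=[0,\tau/M),\qquad I'=[2\tau/M,\min(\beta,M\tau)),
$$
$$
k_z=\sum_{e\ni z}\1_{Q_e\times I},\qquad k'_z=\1_{\hat Q_z\times I'} .
$$
Let $k_{z,j}$ and $k'_{z,j}$ be the translates of these functions in time by $j\tau$, for $0\le j<\beta/\tau$.

On the support of $k_z\otimes k'_z$ we have $D\ge c_M/(\tau\ell^3)$. If $\nu\beta\ge1$, this follows from a single term of the periodization of \eqref{D}. If $\nu\beta<1$, it follows from the terms with $1\le u\le3$, of which there are at least $1/(\nu\beta)$. Each $X$ lies in the support of at most two of the $k_{z,j}$. Hence, with $\alpha=c_M/(2\tau\ell^3)$,
\begin{equation}\label{dom}
\alpha\sum_{z,j}k_{z,j}\otimes k'_{z,j}\le D .
\end{equation}

Independently for each link $(X,Y)$, we attach the \emph{label} $(z,j)$ with probability $\alpha k_{z,j}(X)k'_{z,j}(Y)/D(X,Y)$. With the remaining probability the link stays unlabeled. Let $N_{z,j}$ be the number of links with label $(z,j)$, and write $N_z=N_{z,0}$. The natural scale of these numbers is
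$$
\bar n=\alpha\|k_z\|_1\|k'_z\|_1\ge c'_Mr^3\tau .
$$

A link is called \emph{marked} if it has a label of the form $(z,0)$. Let $\omega$ consist of all links, together with the information which of them are marked. Given $\omega$, the labels of the marked links are independent. A marked link emitted in $Q_e\times I$, where $e=\{z,z'\}$, is called a \emph{coin on $e$} if it is absorbed in $(\hat Q_z\cap\hat Q_{z'})\times I'$. The label of a coin is $z$ or $z'$, with probability $1/2$ each. The labels of the other marked links are determined by $\omega$. Let $n_e$ be the number of coins on $e$.

The next lemma says that below $T_c$ the edges with few coins are very sparse, uniformly in the volume.

\begin{lemma}\label{coins}
For every $\Phi_0>0$ there are $M$ and $c>0$ with the following property. For large $\ell$, if $\Phi(U)\ge\Phi_0$, then for every set $\mathcal E$ of edges
$$
\E\,2^{-\sum_{e\in\mathcal E}n_e}\le e^{-c\tau\ell^3|\mathcal E|}.
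$$
\end{lemma}

The last ingredient is purely probabilistic. It is the only place where it matters that the dimension is larger than two.

\begin{lemma}\label{paths}
There are absolute constants $\eps_1,C>0$ with the following property. Let $n\ge10$, and let $u\ne v$ be vertices of $(\Z/n\Z)^3$. Let $B$ be a random set of vertices with $\PP(S\subset B)\le\eps^{|S|}$ for all $S$, where $\eps\le\eps_1$. Then there is an event $\mathcal G$, determined by $B$ and of probability at least $1-C\eps$, on which one can choose a law on self-avoiding paths from $u$ to $v$ in the complement of $B$ such that
$$
\E\big[\1_{\mathcal G}\big(e^{\theta|\gamma\cap\gamma'|}-1\big)\big]\le C\theta,\qquad 0\le\theta\le\eps_1 .
$$
Here $\gamma,\gamma'$ are independent samples from this law given $B$, and $|\gamma\cap\gamma'|$ is the number of their common vertices.
\end{lemma}

\section{Proof of pair condensation}\label{condensation}

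It remains to prove the lower bound in Theorem \ref{main}. We show that $\C(0)/V^2\ge m^2-C\delta$ for $0<\delta<1/10$, which suffices since $\delta$ is arbitrary. We may assume $m^2>3\delta$. By continuity and compactness in $\beta\in[\beta_0,\infty]$, we then have $\Phi(U)\ge\Phi_0$ for some $\Phi_0>0$ depending on $\delta$. Fix $M$ according to Lemma \ref{coins}, and put
$$
n_*=(m^2-3\delta)\bar n .
$$

\subsection{The number of labels}
We claim that for large $\ell$
\begin{equation}\label{low}
\PP(N_z<n_*)\le2\delta .
\end{equation}
By \eqref{der} there is an $\eps\in(0,\delta]$, independent of $\beta$, such that
$$
\Phi(U-s)\le\Phi(U)-s(m^2-\delta),\qquad 0\le s\le\eps U .
$$
Let $\mathcal L$ be the set of all labels. For $S\subset\mathcal L$ put $D_1=\eps\alpha\sum_{(z,j)\in S}k_{z,j}\otimes k'_{z,j}$. Then $D_1\le\eps D$ by \eqref{dom}, and $\iint D_1=\eps\bar n|S|$. Lemma \ref{mf} gives
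$$
\E(1-\eps)^{\sum_SN_{z,j}}=\frac{\Xi(D-D_1)}{\Xi(D)}\le\exp\big(-\eps(m^2-\delta)\bar n|S|+2\eta\beta V\big).
$$
Let $S_*$ be the set of labels with $N_{z,j}<n_*$. We have $1-\eps\ge e^{-\eps(1+\eps)}$ and $(1+\eps)n_*\le(m^2-2\delta)\bar n$. So Markov's inequality yields
$$
\PP(S_*=S)\le\exp(-\eps\delta\bar n|S|+2\eta\beta V).
$$
Since $\beta V=8r^3\tau|\mathcal L|\le C_M\bar n|\mathcal L|$, we can choose $\eta$ such that $2\eta\beta V\le\frac12\eps\delta^2\bar n|\mathcal L|$. Summing over $S$, we obtain
$$
\PP(|S_*|\ge\delta|\mathcal L|)\le\big(2e^{-\eps\delta^2\bar n/2}\big)^{|\mathcal L|}\le\delta
$$
for large $\ell$. Thus $\E|S_*|\le2\delta|\mathcal L|$. Translation invariance in space and time gives \eqref{low}.

\subsection{Relinking}
For $u,v\in\LL$ let
$$
G_{uv}=\iint k_u(X)G(X,Y)k'_v(Y)\,dX\,dY .
$$
Let $q_\omega$ be the conditional law of the vector $N=(N_z)_{z\in\LL}$ given $\omega$, and let $\1_u$ be the unit vector at $u$. The key inequality is
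\begin{equation}\label{key}
\frac{G_{uv}+G_{vu}}2\ge\frac1\alpha\,\E\sum_N\sqrt{(N_u+1)(N_v+1)\,q_\omega(N+\1_u)\,q_\omega(N+\1_v)} .
\end{equation}

To prove it, let $\Psi_N(\mathbf X)$ be the average of $\bigotimes_zk_z^{\otimes N_z}$ over all permutations of its $\sum_zN_z$ arguments. Define $\Psi'_N(\mathbf Y)$ in the same way from the $k'_z$. Let $W(\mathbf X,\mathbf Y)\ge0$ be the function $w/\Xi(D)$, summed and integrated over additional links with the kernel $D-\alpha\sum_zk_z\otimes k'_z$. Put $a(N)=\prod_z\alpha^{N_z}/N_z!$.

List the emission points and the absorption points of the marked links, in independent random orders. The joint density of these two lists and of $N$ is
$$
q(\mathbf X,\mathbf Y,N)=a(N)\,W(\mathbf X,\mathbf Y)\,\Psi_N(\mathbf X)\,\Psi'_N(\mathbf Y).
$$
The series for $G$ contains one further emission point and one further absorption point. Since $W$ is symmetric in each list,
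$$
G_{uv}=\sum_Na(N)\int W\,\Psi_{N+\1_u}\Psi'_{N+\1_v}\,d\mathbf X\,d\mathbf Y .
$$
We add the same formula for $G_{vu}$ and use the inequality between the arithmetic and the geometric mean. With $a(N)=\alpha^{-1}(N_u+1)a(N+\1_u)$ this gives
$$
\frac{G_{uv}+G_{vu}}2\ge\frac1\alpha\sum_N\int\sqrt{(N_u+1)(N_v+1)\,q(\mathbf X,\mathbf Y,N+\1_u)\,q(\mathbf X,\mathbf Y,N+\1_v)}\,d\mathbf X\,d\mathbf Y .
$$
This is \eqref{key}, except that $N$ is conditioned only on the two lists. By the Cauchy-Schwarz inequality, the right side can only decrease if we condition on $\omega$ as well. Given $\omega$, the orders of the lists are independent of $N$. This proves \eqref{key}.

Let $d_{uv}(\omega)$ be the total variation distance between the laws of $N-\1_u$ and $N-\1_v$ given $\omega$. In \eqref{key} we keep only the terms with $N_u+1\ge n_*$ and $N_v+1\ge n_*$, and we use $\sqrt{st}\ge\min(s,t)$. Together with \eqref{low} this yields
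\begin{equation}\label{key2}
\frac{G_{uv}+G_{vu}}2\ge\frac{n_*}\alpha\,\big(1-\E\,d_{uv}-4\delta\big).
\end{equation}

\subsection{Turning coins along a path}
We show that $\E\,d_{uv}\le\delta$ for large $\ell$, uniformly in $u$ and $v$. Since $d_{uu}=0$, let $u\ne v$. Fix a large integer $n_0$. Let $B$ be the set of vertices which belong to an edge with fewer than $n_0$ coins.

If $S\subset B$, we can assign such an edge to each vertex of $S$. There are at most $6^{|S|}$ assignments, and each of them uses at least $|S|/2$ different edges. Lemma \ref{coins} therefore gives $\PP(S\subset B)\le\eps^{|S|}$ for large $\ell$, with
$$
\eps=6\big(2^{n_0}e^{-c\tau\ell^3}\big)^{1/2},
$$
which tends to zero as $\ell\to\infty$. So Lemma \ref{paths} applies.

Fix $\omega$ in the event $\mathcal G$, and select $n_0$ coins on every edge which has that many. Let $\gamma$ be a path from $u$ to $v$ as in Lemma \ref{paths}, with its edges oriented accordingly. For $e\in\gamma$, let $n_0\xi_e$ be the number of selected coins showing the terminal vertex of $e$, minus the number showing its initial vertex. Given $\omega$, the $\xi_e$ are independent, with mean zero and variance $1/n_0$.

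Consider the probability densities $f^\pm_\gamma=\prod_{e\in\gamma}(1\pm\xi_e)$. Under $f_\gamma^+$, one randomly chosen selected coin on each edge of $\gamma$ is forced to show the terminal vertex, and all other coins stay fair. Under $f_\gamma^-$ it is forced to show the initial vertex. Turning these coins over changes $N$ by $\1_v-\1_u$. Hence the law of $N-\1_u$ under $f^-_\gamma$ equals the law of $N-\1_v$ under $f^+_\gamma$.

The same is then true for the averages $f^\pm$ of $f^\pm_\gamma$ over $\gamma$. Taking norms with respect to the fair coins, we get
$$
d_{uv}\le\tfrac12\|f^+-1\|_2+\tfrac12\|f^--1\|_2,\qquad
\|f^\pm-1\|_2^2\le\E_{\gamma,\gamma'}\big(1+n_0^{-1}\big)^{|\gamma\cap\gamma'|}-1 .
$$
Lemma \ref{paths} with $\theta=1/n_0$ gives $\E\,d_{uv}\le C\eps+Cn_0^{-1/2}$. This is at most $\delta$ if we choose first $n_0$ and then $\ell$ large.

\subsection{Conclusion}
By \eqref{key2} and the definition of $n_*$, for all $u,v$,
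$$
\frac{G_{uv}+G_{vu}}2\ge(m^2-8\delta)\,\|k_u\|_1\|k'_v\|_1 .
$$
The function $\sum_vk'_v=27\cdot\1_{\Lambda\times I'}$ is constant in space. By translation invariance, the average of $G_{uv}/(\|k_u\|_1\|k'_v\|_1)$ over $u$ and $v$ is therefore the average of $\C(t'-t)/V^2$ over $t\in I$ and $t'\in I'$. Here $0\le t'-t\le M/\nu$, so \eqref{Ct} gives
$$
\frac{\langle P_0^\dagger P_0\rangle}{V^2}\ge m^2-8\delta-\frac{C_{\ell,\nu}M}{V}.
$$
This proves Theorem \ref{main}. \qed

\section{Proof of Lemma \ref{mf}}

We first compute the response of the fermions to a pairing field which is constant on large cubes. The error is proportional to the volume of these cubes, whatever happens outside. This will be needed again in Section \ref{coinsproof}.

\begin{lemma}\label{block}
For every $\eta>0$ there is an $R_0$ with the following property. Let $\Omega\subset\Lambda$ be a union of disjoint cubes of side $R\ge R_0$. Let $\Delta\ge0$ be constant on each cube and zero outside $\Omega$. Let $H'$ be the operator \eqref{Ham} with the integral restricted to $\Lambda\setminus\Omega$. Then, for all $\beta,\nu,\ell$,
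$$
\bigg|\frac1\beta\ln\frac{\Tr e^{-\beta(H'-P(\Delta)-P(\Delta)^\dagger)}}{\Tr e^{-\beta H'}}-\int_\Omega p(\Delta(x))\,dx\bigg|\le\eta\int_\Omega(1+\Delta(x))\,dx .
$$
\end{lemma}

\begin{proof}
Put $R'=R-3\sqrt R$. For each cube $Q$ choose a real smooth function $\vartheta$, supported at distance at least $\sqrt R$ from the complement of $Q$, with
$$
\sum_{j\in\Z^3}\vartheta(x+jR')^2=1,\qquad |\nabla\vartheta|+|\nabla^2\vartheta|\le CR^{-1/2}.
$$
Let $\kappa\ge1$ be a momentum cutoff. The functions
$$
u_k=R'^{-3/2}\,\vartheta(x)\,e^{ik\cdot x},\qquad k\in\tfrac{2\pi}{R'}\Z^3,\quad|k|\le\kappa,
$$
are orthonormal, and $\bar u_k=u_{-k}$. There are at most $C\kappa^3R^3$ of them. Let $\Pi_Q$ project onto their span, and let $\Pi=\sum_Q\Pi_Q$.

Put $h=-\nabla^2-\mu$ and $B_Q=\int_Q|\chi_x\rangle\langle\chi_x|\,dx$. For large $R$ we have $B_Qu_k=\chi*\chi*u_k$, and therefore
\begin{equation}\label{approx}
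\|(h-\epsilon(k))u_k\|_2+\|(B_Q-\hat\chi(k)^2)u_k\|_2\le C\kappa R^{-1/2}.
\end{equation}
Write $h=\Pi^\perp h\Pi^\perp+h\Pi+\Pi h\Pi^\perp$, and similarly for $B_Q$ with $\Pi_Q$. By \eqref{approx}, up to errors of trace norm $C\kappa^4R^{5/2}$ per cube,
$$
h\simeq\Pi^\perp h\Pi^\perp+\sum_{Q,k}\epsilon(k)|u_k\rangle\langle u_k|,\qquad
B_Q\simeq\Pi_Q^\perp B_Q\Pi_Q^\perp+\sum_k\hat\chi(k)^2|u_k\rangle\langle u_k| .
$$
Since $B_Q\ge0$ has trace $R^3$, the positive operator $\Pi_Q^\perp B_Q\Pi_Q^\perp$ has trace
$$
R^3\Big(\int_{|k|>\kappa}\hat\chi(k)^2\frac{dk}{(2\pi)^3}+o(1)\Big),\qquad R\to\infty .
$$

For a trace class operator $B$, both $d\Gamma_\sigma(B)$ and $\iint B(x,y)c_\downarrow(y)c_\uparrow(x)\,dx\,dy$ have norm at most $\|B\|_1$, by the singular value decomposition. We choose first $\kappa$ and then $R$ large. Up to an error of norm $\frac\eta4\int_\Omega(1+\Delta)$, the operator $H'-P(\Delta)-P(\Delta)^\dagger$ then equals
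$$
H_\perp+\sum_{Q,k}\Big[\epsilon(k)\big(n_\downarrow(u_k)+n_\uparrow(u_{-k})\big)-\Delta_Q\hat\chi(k)^2\big(c_\downarrow(u_k)c_\uparrow(u_{-k})+{\rm h.c.}\big)\Big].
$$
Here $n_\sigma(u)=c^\dagger_\sigma(u)c_\sigma(u)$, and $H_\perp$ does not depend on $\Delta$. It acts only on the bosons and on the fermions in the range of $\Pi^\perp$, because $\Pi\chi_x=0$ for $x\notin\Omega$.

The trace of the exponential therefore factorizes. Each square bracket contributes $4e^{-\beta\epsilon(k)}\cosh^2(\beta E(k)/2)$. Dividing by the same expression for $\Delta=0$, we obtain Riemann sums for $p(\Delta_Q)$. The integrand of $p$ is bounded by $\Delta\hat\chi^2$, and it is Lipschitz in $\epsilon$ and in $\Delta\hat\chi^2$, uniformly in $\beta$. So these sums differ from $R^3p(\Delta_Q)$ by at most $\frac\eta2R^3(1+\Delta_Q)$ for large $\kappa$ and $R$.
\end{proof}

\subsection{Lower bound}
We use the Gibbs variational principle with a product state. For the molecules we take the free Gibbs state, displaced by the constant $\Delta_*/g$. The displacement preserves the entropy and costs the energy $V\Delta_*^2/U$. Hence
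$$
Z\ge Z_B\,e^{-\beta V\Delta_*^2/U}\,\Tr e^{-\beta(H_F-\Delta_*P_0-\Delta_*P_0^\dagger)} .
$$
Lemma \ref{block} with $\Omega=\Lambda$ proves (a).

\subsection{Upper bound}
Let $\eta'>0$ be small. Divide every cell into $J^4$ congruent \emph{boxes} $c$, of space-time volume $|c|$. Let $\underline D\ge0$ be the infimum of $D'$ on each product of two boxes.

The boxes have side at most $M\ell/J$ and duration at most $1/(\nu J)$. The function $d$ in \eqref{D} is integrable and continuous away from the origin, and $D_1$ is constant on products of boxes. By monotone convergence we can therefore fix $J$, independently of the parameters in \eqref{range}, such that
\begin{equation}\label{rest}
\iint(D'-\underline D)\le\eta'\beta V .
\end{equation}

We expand $\Xi(D')$ in links of the two types $\underline D$ and $D'-\underline D$, and we fix the links of the second type. Since $w$ is symmetric, the sum over the links of the first type is
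\begin{equation}\label{inner}
\sum_n\frac1{(n!)^2}\int w\,\per\big(\underline D(X_i,Y_j)\big)_{i,j=1}^n\,d\mathbf X\,d\mathbf Y ,
\end{equation}
where $w$ also contains the endpoints of the fixed links. Let $m_c$ and $m'_c$ be the numbers of the $X_i$ and of the $Y_i$ in the box $c$. We estimate the permanent and the integral of $w$ separately.

The functions $U_1,U_2$ are constant on boxes and take values in $[U/2,2U]$. By the Schur test, the matrix $|c|\,\underline D(c,c')\,(U_1(c)U_2(c'))^{-1/2}$ is a contraction, and so is its bosonic second quantization. Taking a matrix element of the latter between two occupation number states, we find
\begin{equation}\label{perm}
\per\big(\underline D(X_i,Y_j)\big)\le\prod_c\Big(\frac{U_1(c)}{|c|}\Big)^{m_c/2}\Big(\frac{U_2(c)}{|c|}\Big)^{m'_c/2}\sqrt{m_c!\,m'_c!}\,.
\end{equation}

Let $W(m,m')$ be the integral of $w/(n!)^2$ over the configurations with the given numbers $m_c,m'_c$. Let $h,h'\ge0$ be constant on boxes, and put $\bar h=(h+h')/2$. The series $\sum_{m,m'}W(m,m')\prod_ch_c^{m_c}(h'_c)^{m'_c}$ is $Z_F^{-1}$ times a trace as in \eqref{holder}. Its Hamiltonian is
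$$
H(t)=H_F-P(h(\cdot,t))-P(h'(\cdot,t))^\dagger ,
$$
and the endpoints of the fixed links are the insertions. All terms of the series are nonnegative. So \eqref{holder} and Lemma \ref{block} with $\Omega=\Lambda$ give, for large $\ell$,
\begin{equation}\label{W}
W(m,m')\prod_ch_c^{m_c}(h'_c)^{m'_c}\le\exp\Big(|c|\sum_c\big[p(\bar h_c)+\eta'(1+\bar h_c)\big]\Big).
\end{equation}

For given $m,m'$ we choose $h_c^2=U_1(c)m_c/|c|$ and $(h'_c)^2=U_2(c)m'_c/|c|$. Put $\bar U=(U_1+U_2)/2$. By the Cauchy-Schwarz inequality and Stirling's formula,
$$
\frac{m_c+m'_c}2\ge|c|\,\frac{\bar h_c^2}{\bar U(c)},\qquad
\sqrt{\frac{j!}{j^j}}\le C_{\eta'}(1+j)^{-2}e^{-(1-\eta')j/2}.
$$
Combining this with \eqref{perm} and \eqref{W}, the contribution of $(m,m')$ to \eqref{inner} is at most
$$
\prod_c\frac{C_{\eta'}^2}{(1+m_c)^2(1+m'_c)^2}\exp\Big(|c|\Big[p(\bar h_c)+\eta'(1+\bar h_c)-(1-\eta')\frac{\bar h_c^2}{\bar U(c)}\Big]\Big).
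$$
Since $p(\Delta)\le\Delta$, the square bracket is negative unless $\bar h_c\le C$. It is therefore at most $\Phi(\bar U(c))+C\eta'$.

We sum over $m$ and $m'$, and then over the links of the second type using \eqref{rest}. The result is
$$
\ln\Xi(D')\le\int\Phi(\bar U)\,dX+\big(C\eta'+C'_{\eta'}/|c|\big)\beta V .
$$
Since $|c|\ge c_{M,J}\,\tau\ell^3\to\infty$, this proves (b). \qed

\section{Proof of Lemma \ref{coins}}\label{coinsproof}

Let $\Omega=\bigcup_{e\in\mathcal E}Q_e$. Let $H_s$ be the operator \eqref{Ham} with $g$ replaced by $sg$ on $\Omega$, and let $Z_s=\Tr e^{-\beta H_s}$. Thus $Z_1=Z$.

We first show that switching off the coupling in $\Omega$ is costly. By \eqref{pos}, we decrease $\Xi(D)$ if we drop all links with exactly one endpoint over $\Omega$. What remains is the link expansion of a system with two independent copies of the molecular field. The first copy is coupled to the fermions outside $\Omega$ and the second one inside.

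To this system we apply the Gibbs variational principle. We put the second copy in the free Gibbs state, displaced by
$$
f(x)=\frac{\Delta_*}g\Big(1-\frac{\dist(x,\Omega)}\ell\Big)_+ .
$$
Since $r\ge M\ell$, the displacement costs the energy
$$
\nu\int\big(f^2+\ell^2|\nabla f|^2\big)\le\frac{\Delta_*^2}U\,|\Omega|\,(1+C/M).
$$
The fermions then see the pairing field $\Delta_*\1_\Omega$, so that
$$
Z\ge e^{-\beta|\Omega|(1+C/M)\Delta_*^2/U}\,\Tr e^{-\beta(H_0-P(\Delta_*\1_\Omega)-P(\Delta_*\1_\Omega)^\dagger)} .
$$
By Lemma \ref{block}, $Z\ge Z_0\,e^{\beta|\Omega|\Phi_0/2}$ for large $M$ and $\ell$. As $\ln Z_s$ is convex in $s$,
\begin{equation}\label{half}
Z_{1/2}\le Z\,e^{-\beta|\Omega|\Phi_0/4}.
\end{equation}

Next we fix the links emitted in $\Omega\times I$ and sum over all other links. The result is $(Z_FZ_B)^{-1}$ times a trace as in \eqref{holder}, with the endpoints of the fixed links as insertions. The Hamiltonian is $H_\mu+g\int_\Omega b^\dagger P$ for $t\in I$, and $H_\mu$ at all other times. The real part of the former operator is $H_{1/2}$. So \eqref{holder} and \eqref{half} give, for every $0\le\phi\le1$,
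\begin{equation}\label{gen}
\E\prod_{i:\,X_i\in\Omega\times I}\phi(X_i,Y_i)\le\exp\Big(-\frac{\Phi_0}4|\Omega||I|+\int_{\Omega\times I}dX\int dY\,\phi D\Big).
\end{equation}

It remains to see that a typical link emitted in $Q_e\times I$ has a fair chance to be a coin. Let $e=\{z,z'\}$ and $X\in Q_e\times I$. The link $(X,Y)$ is a coin with probability
$$
\sigma(X,Y)=\frac{2\alpha}{D(X,Y)}\,\1\big[Y\in(\hat Q_z\cap\hat Q_{z'})\times I'\big].
$$
We discard three sets of $Y$, each of mass at most $C/M$ for the measure $D(X,Y)\,dY$.

The first set consists of the points at spatial distance more than $r$ from $X$. Its mass is small by \eqref{D} and Chebyshev's inequality. All other points lie over $\hat Q_z\cap\hat Q_{z'}$.

The second set consists of the points whose time is not in $I'$. The times in $[0,2\tau/M)$ have mass at most $4U/M$, because $\pi\le2/\tau$. Times beyond $M\tau$ exist only if $\nu\tau\ge1/2$, and then their mass is at most $Ce^{-M/2}$.

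For the third set, split the periodization of \eqref{D} according to whether $u<1/M$. The part with $u<1/M$ has mass at most $U/M$, and the other part is bounded by $C_M/(\tau\ell^3)$. So the set where $D>2C_M/(\tau\ell^3)$ has mass at most $2U/M$.

Outside these three sets, $\sigma$ is bounded below by a positive constant depending only on $M$. We choose $M$ large and then $s\in(0,1)$ small. The function $\phi=(1-\sigma/2)^{1/s}$ then satisfies $\int\phi D\,dY\le\Phi_0/8$ for all $X\in\Omega\times I$. By Jensen's inequality and \eqref{gen}, with products over the links emitted in $\Omega\times I$,
$$
\E\,2^{-\sum_{e\in\mathcal E}n_e}=\E\prod\phi^s\le\Big(\E\prod\phi\Big)^s\le e^{-s\Phi_0|\Omega||I|/8}.
$$
Since $|\Omega||I|\ge\tau\ell^3|\mathcal E|$, the lemma follows. \qed

\section{Proof of Lemma \ref{paths}}

All distances in this section refer to the maximum norm.

\subsection{Paths which rarely meet}
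Lift $u$ and $v$ to $\Z^3$ such that $K=|v-u|\le n/2$. We may assume that the first coordinate of $v-u$ has absolute value $K$. In the spirit of \cite{HM}, let
$$
F(t)=c_0\sum_{i\ge0}\sum_j2^{3i/4}\,\zeta_{i,j}\,\big(1-|2^{-i}t-j|\big)_+,\qquad 0\le t\le K .
$$
The $\zeta_{i,j}$ are independent and uniform in $[-1,1]^2$, and we include only the tent functions supported in $[0,K]$. Then $F(0)=F(K)=0$. For small $c_0$, the function $F$ has Lipschitz constant at most $1/10$.

Let $\gamma_0$ be a nearest-neighbor path from $u$ to $v$ which follows the points $u+t(v-u)/K+(0,F(t))$, $t=0,\dots,K$, within a bounded distance. It uses a bounded number of vertices for each $t$. Let $\gamma_0'$ be built from an independent copy $F'$, and put $d_t=|F(t)-F'(t)|$. By the Lipschitz bound, every vertex of $\gamma_0$ with parameter $t$ is at distance at least $cd_t-C$ from $\gamma'_0$. This also holds on the torus, because $K\le n/2$ and $d_t\le n/10$.

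We claim that for small $\theta$
\begin{equation}\label{eit}
\E\exp\Big(\theta\sum_{t=0}^Ke^{-d_t}\Big)\le1+C\theta .
\end{equation}
Let $0\le t_1<\dots<t_p\le K$. Put $t_0=0$ and $l_a=\min(t_a-t_{a-1},K-t_a)$. If $l_p\ge4$, there is a tent function of scale $2^i\in(l_p/4,l_p/2]$ which is supported in $(t_{p-1},K)$ and is at least $1/2$ at $t_p$. Its coefficient does not affect $F(t_1),\dots,F(t_{p-1})$. Given all other coefficients, it spreads $F(t_p)$ uniformly over a square of side at least $cl_p^{3/4}$. Integrating over this coefficient and iterating, we get
$$
\E\prod_{a=1}^pe^{-d_{t_a}}\le\prod_{a=1}^pC(1+l_a)^{-3/2}.
$$
The sum of the right side over $t_1<\dots<t_p$ is at most $C^p$. Now \eqref{eit} follows by expanding the upper bound $\prod_t(1+2\theta e^{-d_t})$ for the exponential.

\subsection{Detours}
Call a set of vertices \emph{$j$-connected} if it is connected by steps of length at most $j$. The number of $2$-connected sets of size $s$ containing a given vertex is at most $C^s$. Let $\mathcal G$ be the event that every $2$-connected component $S$ of $B$ has fewer than $n/4$ vertices and is at distance more than $2|S|$ from $u$ and $v$. Counting connected sets gives $\PP(\mathcal G^c)\le C\eps$.

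On $\mathcal G$, all $1$-connected components of the periodic lift of $B$ are finite. None of them contains $u$ or $v$, or separates one of these points from infinity. We use the following theorem, see \cite[Lemma 2.23]{Ke} and \cite{T}. \emph{Let $S\subset\Z^3$ be finite and $1$-connected. Consider the vertices at distance one from $S$ which can be joined to infinity by a nearest-neighbor path avoiding $S$. These vertices form a nearest-neighbor connected set.} We call this set the exterior boundary of $S$. If $S$ is a $1$-connected component of the lift of $B$, its exterior boundary contains no vertex of that lift.

Follow $\gamma_0$ until it is about to enter such a component $S$. The present vertex and the vertex after the last visit of $\gamma_0$ to $S$ both lie in the exterior boundary of $S$, since they are joined to $u$ and to $v$, respectively, without meeting $S$. Connect them inside this boundary, and continue along $\gamma_0$ in the same way. Finally project to the torus and erase loops. This defines a self-avoiding path $\gamma$ from $u$ to $v$ which avoids $B$.

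Let $\gamma'$ be obtained in the same way from $\gamma'_0$. A common vertex of $\gamma$ and $\gamma'$ which is not common to $\gamma_0$ and $\gamma'_0$ is at distance one from a $2$-connected component of $B$ that comes within distance one of both $\gamma_0$ and $\gamma'_0$. Let $\mathcal S$ be the family of all $2$-connected sets which come within distance one of both paths. Then
$$
|\gamma\cap\gamma'|\le C\sum_te^{-d_t}+27\sum_{\substack{S\in\mathcal S\\ S\text{ component of }B}}|S| .
$$

Fix $F$ and $F'$. Distinct components are disjoint, so expanding the product and using the assumption on $B$ gives
$$
\E\prod_{\substack{S\in\mathcal S\\ S\text{ component of }B}}e^{27\theta|S|}\le\exp\Big(\sum_{S\in\mathcal S}\eps^{|S|}\big(e^{27\theta|S|}-1\big)\Big).
$$
A set $S\in\mathcal S$ which comes within distance one of $\gamma_0$ at the parameter $t$ has at least $cd_t-C$ vertices. For small $\eps_1$, the last sum is therefore at most $C\theta\sum_te^{-d_t}$. The lemma now follows from \eqref{eit}. \qed

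\end{document}
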